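\documentclass{amsart}
\usepackage{amssymb}
\def\R{\mathbb{R}}
\def\Z{\mathbb{Z}}
\def\T{\mathbb{T}}
\def\epsi{\varepsilon}
\def\Op{\operatorname{Op}}
\def\bk{\mathbf{k}}
\def\bB{\mathbf{B}}
\def\cA{\mathcal{A}}
\def\cK{\mathcal{K}}
\def\cD{\mathcal{D}}
\def\cI{\mathcal{I}}
\def\cH{\mathcal{H}}
\def\fA{\mathfrak{A}}
\def\hcl{h_{\rm cl}}
\def\heff{h_{\rm eff}}
\newtheorem{The}{Theorem}[section]
\newtheorem{Lem}[The]{Lemma}
\newtheorem*{Con}{Condition}
\newtheorem*{Rem}{Remark}
\numberwithin{equation}{section}
\begin{document}
\title[Charge Carriers in an Interacting Insulator]{Semiclassical Limit for Charge Carriers in an Interacting Insulator}
\author{Claude}
\date{Autonomous unpublished manuscript}
\begin{abstract}
We study interacting fermions on $\Z^d$ with a gapped ground state, subject to slowly varying potentials $A(\epsi x)$ and $W(\epsi x)$ of order one. We prove that, as $\epsi\to0$, a carrier in an isolated quasiparticle band follows the semiclassical equations of motion over times of order $\epsi^{-1}$, with the exact many-body dispersion relation as its kinetic energy. The interaction may have any strength, and the spectral hypotheses concern only the system without fields. We verify them for weakly interacting band insulators.
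\end{abstract}
\maketitle

\section{Introduction}

The transport theory of semiconductors starts from the rule that an electron added to an insulating crystal moves like a classical particle \cite{AM}. If the carrier has charge $q$ and energy $E(\kappa)$ at quasimomentum $\kappa$, then in slowly varying potentials $A$, $W$ it should obey
\begin{equation}\label{scl}
\dot r=\nabla E(\kappa),\qquad
\dot\kappa_i=-q\,\partial_iW(r)+q\sum_j(\partial_iA_j-\partial_jA_i)(r)\,\dot r_j .
\end{equation}
The rule is usually explained for independent electrons, where $E$ is a Bloch band. In a crystal, however, the carrier interacts with all the other electrons and cannot be told apart from them. Kohn \cite{Kohn}, Klein \cite{Klein} and Ambegaokar \cite{Amb} argued on a formal level that a one-particle description survives, with $E$ the exact excitation energy of the many-body system.

Our purpose is to derive \eqref{scl} from the many-body Schr\"odinger equation. We know of no earlier proof for a model in which a macroscopic number of electrons interact.

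We treat fermions on the infinite lattice with interactions of finite range. A typical Hamiltonian is
\begin{equation}\label{typical}
H^\epsi=\sum_{x,y}e^{i\theta^\epsi_{xy}}\,c_x^*\,t(x-y)\,c_y+\sum_{x,y}v(x-y)\,n_xn_y+\sum_xW(\epsi x)\,n_x ,
\end{equation}
where $\theta^\epsi_{xy}$ is the line integral of $A(\epsi\,\cdot)$ from $y$ to $x$. The forces are of order $\epsi$, so the dynamics has to be followed over times of order $\epsi^{-1}$. The potentials act on all the $\epsi^{-d}$ electrons in their range. They polarize the ground state, and in general they close the gap above it. Moreover, the carrier contributes one unit to a charge of order $\epsi^{-d}$. An error $o(1)$ in the wave function is therefore too large to determine its charge density.

Three lines of work come close to this problem. For independent electrons and $A=0$, H\"overmann, Spohn and Teufel \cite{HST} obtained \eqref{scl} from the convergence of Heisenberg operators. Magnetic fields and corrections of all orders were added in \cite{PST}. The method extends to one electron dressed by a massive Bose field \cite{TS}, and for photons an effective dynamics up to times $\epsi^{-2/3}$ is derived in \cite{BCFFS}. In all these problems the external potential acts on a single particle.

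A second line is the adiabatic theory of gapped many-body systems \cite{BDF,MT}. Teufel \cite{Teufel} constructed almost stationary states in the presence of a slowly varying electric potential which closes the gap, and \cite{HT} requires a gap only in the bulk. These results describe the filled sea, but not the motion of a carrier in it.

Thirdly, quasiparticles of gapped lattice systems are well understood in the absence of fields. They exist in weakly coupled spin systems \cite{Yar}, they are created by almost local operators \cite{Hae}, and they have a scattering theory \cite{BDN}.

We take our key idea from \cite{HST}, where it is adapted from \cite{AE}. The slowly varying perturbation is split into a part which respects the spectral subspace and a commutator with the Hamiltonian. The commutator is removed, and the remaining dynamics is treated by one-particle semiclassics. We apply this splitting to each local term of $H^\epsi$, in the form given to it by Hastings and Wen \cite{HW,BMNS}. It normally needs a gap, which $H^\epsi$ does not have. But in a region of size $\epsi^{-1/(2d+2)}$, up to a gauge transformation and a multiple of the charge, $H^\epsi$ differs from the unperturbed Hamiltonian by an operator of small norm. This local gap suffices to decouple the sea to all orders in $\epsi$, also for $A\neq0$. A second splitting, now with the reduced resolvent at the quasiparticle band, decouples the carrier. The band has to be isolated only in the energy-momentum spectrum and only at the momenta which the carrier visits.

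The paper is organized as follows. Section \ref{s2} describes the system without fields, and Section \ref{s3} contains the main results. Their consequences for the charge and energy distributions are discussed in Section \ref{s4}. The proofs are given in Sections \ref{s5} to \ref{s8}. Section \ref{s9} explains what remains open.

\section{Gapped lattice fermions}\label{s2}

Let $\fA$ be the $C^*$-algebra generated by fermionic annihilation operators $c_{x,j}$, $x\in\Z^d$, $j=1,\dots,\nu$, and let $\fA_X$ be the subalgebra belonging to $X\subset\Z^d$. We set $n_x=\sum_jc^*_{x,j}c_{x,j}$ and denote the translations by $\tau_x$. A real function $\chi$ on $\Z^d$ defines the gauge transformation $\gamma_\chi(c^*_{y,j})=e^{i\chi(y)}c^*_{y,j}$. For $\chi(y)=a\cdot y$ we write $\gamma_a$. An operator has {\em charge} $q$ if every constant $\chi$ multiplies it by $e^{iq\chi}$, and it is {\em neutral} if $q=0$.

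Similarly to \cite{KS}, we measure localization around $x$ by the norms
\[
\|B\|_{x,n}=\|B\|+\sup_{R\ge0}\,(1+R)^n\operatorname{dist}\big(B,\fA_{\{y:|y-x|\le R\}}\big).
\]
The elements for which they are all finite form the Fr\'echet algebra $\cA$ of {\em almost local} operators. $\cA_q$ is its subspace of charge $q$. For even $O$, approximating both factors on balls gives
\begin{equation}\label{comm}
\|[O,B]\|_{x,n}\le C_n\langle x-y\rangle^{-n}\|O\|_{y,2n}\|B\|_{x,2n},\qquad\langle x\rangle=1+|x|.
\end{equation}
An {\em interaction} is a family $\Psi=(\Psi_x)$ of even self-adjoint elements such that $\sup_x\|\Psi_x\|_{x,n}<\infty$ for all $n$. By \eqref{comm}, $[\Psi,B]=\sum_x[\Psi_x,B]$ is a continuous derivation of $\cA$. We use the Lieb--Robinson bounds \cite{NSY1,NSY2} in the following form.

\smallskip
\noindent(LR) {\em An interaction which depends continuously on time, with uniform bounds, generates automorphisms $\alpha_{t,s}$ of $\fA$. For every $n$ there is an $n'$ such that $\|\alpha_{t,s}B\|_{x,n}\le C\|B\|_{x,n'}$. The constant depends only on $n$, on $|t-s|$ and on the bounds for the interaction. For interactions of finite range it grows at most polynomially in $|t-s|$.}
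\smallskip

Fix a finite set $X_0\ni0$ and a neutral self-adjoint $h\in\fA_{X_0}$, which includes the chemical potential. Let $LB=\sum_x[\tau_xh,B]$, and let $\alpha_t=e^{itL}$ be the dynamics without fields.

\begin{Con}[$\mathrm{C_{gap}}$]
$\omega$ is a state invariant under $\alpha_t$, translations and constant gauge transformations. In its GNS representation $(\cH,\Omega)$ define the energy $H_0$ and the quasimomentum $\bk$, with values in $\T^d=\R^d/2\pi\Z^d$, by
\[
e^{itH_0}B\Omega=\alpha_t(B)\Omega,\qquad e^{-ix\cdot\bk}B\Omega=\tau_x(B)\Omega .
\]
There is a $\Delta>0$ such that $H_0\ge\Delta$ on the orthogonal complement of $\Omega$.
\end{Con}

Let $\cH_q$ be the closure of $\cA_q\Omega$. The carrier is described by

\begin{Con}[$\mathrm{C_{band}}$]
Let $q\ne0$, let $\cK\subset\T^d$ be open, and let $E\in C^\infty(\cK,\R)$. In a neighborhood of the graph of $E$, the joint spectrum of $(H_0,\bk)$ on $\cH_q$ coincides with this graph. Let $P$ be the corresponding spectral projection. There are $O_1,\dots,O_m\in\cA_q$ and $c>0$ such that
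\begin{equation}\label{weight}
\sum_{x,j}|\langle\tau_x(O_j)\Omega,\xi\rangle|^2\ge c\|\xi\|^2\qquad\text{for all }\xi\in\operatorname{Ran}P .
\end{equation}
\end{Con}

For $O_j=c^*_{0,j}$, the bound \eqref{weight} says that the quasiparticle weight does not vanish. The band may be degenerate and may have nonzero Chern numbers.

For $B,B'\in\cA_q$ and $O\in\cA_0$ we put
\[
\mathsf m(B,O,B')=\omega\big(B^*(O-\omega(O))B'\big).
\]
The next lemma uses only ($\mathrm{C_{gap}}$). Its methods are those of \cite{HK,Hae,BDN}.

\begin{Lem}\label{cluster}
{\rm(i)} Let $g$ be a function on $\R\times\T^d$ which is bounded together with all its derivatives. There is a continuous, charge preserving linear map $B\mapsto B_g$ on $\cA$ with $B_g\Omega=g(H_0,\bk)B\Omega$.

{\rm(ii)} Let $q\neq0$, $B,B'\in\cA_q$ and $O\in\cA_0$. For every $n$ there is an $n'$ such that
\begin{align*}
|\omega(B^*B')|&\le C\langle x-y\rangle^{-n}\|B\|_{x,n'}\|B'\|_{y,n'},\\
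|\mathsf m(B,O,B')|&\le C\langle x-z\rangle^{-n}\langle y-z\rangle^{-n}\|B\|_{x,n'}\|O\|_{z,n'}\|B'\|_{y,n'} .
\end{align*}

{\rm(iii)} $\sum_z\mathsf m(B,n_z,B')=q\,\omega(B^*B')$ and $\sum_z\mathsf m(B,\tau_zh,B')=\langle B\Omega,H_0B'\Omega\rangle$.
\end{Lem}
\begin{proof}
Write $g(\lambda,k)/(1+\lambda^2)=\sum_x\int G(t,x)e^{it\lambda-ix\cdot k}dt$. The function $G$ is bounded and decays faster than any power. By (LR),
\begin{equation}\label{filter}
B_g=\sum_x\int G(t,x)\,\alpha_t\tau_x\big((1+L^2)B\big)\,dt
\end{equation}
has the properties in (i). It also satisfies $B_g^*\Omega=\bar g(-H_0,-\bk)B^*\Omega$.

Choose a real $g=g(\lambda)$ equal to $1$ for $\lambda\le-\Delta$ and to $0$ for $\lambda\ge0$, and write $B^\flat=B_g$. Then $B^\flat\Omega=0$ and $(B^\flat)^*\Omega=B^*\Omega-\omega(B^*)\Omega$. Hence, with either sign,
\begin{equation}\label{flat}
\omega(BY)-\omega(B)\omega(Y)=\omega(B^\flat Y\pm YB^\flat).
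\end{equation}
Let $B,Y$ have definite parity, and let $Y$ be supported at distance at least $R$ from $x$. Taking the graded commutator in \eqref{flat}, we bound the left side by $CR^{-n}\|B\|_{x,n'}\|Y\|$. This gives the first bound in (ii), since charged operators have expectation zero.

Among three points of diameter $R$, one is at distance at least $R/2$ from both others. Approximate the three factors in $\mathsf m$ on balls of radius $R/8$ and move the isolated one to the left. As each factor has expectation zero, the second bound follows.

Finally, \eqref{flat} gives $\mathsf m(B,O,B')=\omega(B^*[O,B'])+\omega([(B^*B')^\flat,O])$. Sum this over the translates of $O=n_0$ or $O=h$. The last term drops out because $B^*B'$ is neutral and $\omega\circ L=0$.
\end{proof}

For a smooth function $a(k)=\sum_z\check a(z)e^{-ik\cdot z}$ we set
\[
B\star a=\sum_z\tau_z(B)\check a(z),
\]
so that $(B\star a)\Omega=a(\bk)B\Omega$. The same formula is used when $B$ is a row of operators and $a$ is a matrix or a column.

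\begin{Lem}\label{frame}
Let $\cK'$ be open with compact closure in $\cK$. Then $E$ can be changed outside a neighborhood of $\overline{\cK'}$ into a smooth function on $\T^d$, and there is a row $\bB=(B_1,\dots,B_m)\in\cA_q^m$, such that the following holds.

{\rm(i)} $H_0B_j\Omega=E(\bk)B_j\Omega$. The map $Sf=\sum_x\tau_x(\bB)f(x)\,\Omega$ is bounded from $\ell^2(\Z^d;\mathbb C^m)$ to $\cH$, and $SS^*=P$ on vectors with momenta in $\cK'$. In Fourier space $S^*S$ is a smooth matrix $\Pi(k)$, which is a projection for $k\in\cK'$.

{\rm(ii)} There are continuous linear maps $\mathsf R:\cA_q\to\cA_q$ and $\rho:\cA_q\to C^\infty(\T^d;\mathbb C^m)$ such that, for every $B\in\cA_q$,
\begin{equation}\label{division}
1_{\cK'}(\bk)\big(B-L\mathsf RB+(\mathsf RB)\star E-\bB\star\rho(B)\big)\Omega=0 .
\end{equation}
\end{Lem}
\begin{proof}
Take $\zeta\in C_c^\infty(\cK)$ real and equal to one near $\overline{\cK'}$, and change $E$ only outside $\operatorname{supp}\zeta$. Take $\vartheta\in C_c^\infty(\R)$ equal to one near $0$, with support so small that $\zeta(\bk)\vartheta(H_0-E(\bk))=\zeta(\bk)P$ on $\cH_q$.

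By Lemma \ref{cluster}(i) there are $B_j'\in\cA_q$ with $B_j'\Omega=\zeta(\bk)PO_j\Omega$. Let $S'$ be the corresponding map. By Lemma \ref{cluster}(ii), $S'^*S'$ is a smooth matrix $Z'(k)$. The operator $S'S'^*$ commutes with $\bk$ and vanishes on $\ker P$. By \eqref{weight} it is at least $c$ on the part of $\operatorname{Ran}P$ with momenta in $\cK'$. Choose a smooth real $\varphi$ with $\varphi(s)=s^{-1/2}$ for $s\ge c$, and put $\bB=\bB'\star\varphi(Z')$. Then $SS^*=S'S'^*\varphi(S'S'^*)^2$, which proves (i).

For (ii) let $\mathsf RB=B_g$ with $g(\lambda,k)=(1-\vartheta(\lambda-E(k)))/(\lambda-E(k))$. Let $\rho(B)$ be the Fourier transform of the rapidly decreasing sequence $S^*B\Omega$. On momenta in $\cK'$ we have $(H_0-E(\bk))\mathsf R(B)\Omega=(1-P)B\Omega$ and $(\bB\star\rho(B))\Omega=SS^*B\Omega=PB\Omega$.
\end{proof}

We call the rank of $\Pi(k)$ the {\em multiplicity} of the band.

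\section{Main results}\label{s3}

In addition to ($\mathrm{C_{gap}}$) and ($\mathrm{C_{band}}$) we assume
\begin{Con}[$\mathrm{C_{ex}}$]
$A\in C_c^\infty(\R^d;\R^d)$ and $W\in C_c^\infty(\R^d;\R)$.
\end{Con}
\noindent This allows for constant electric and magnetic fields in any bounded macroscopic region. A {\em field configuration} is a bounded function $F(x)=(\theta(x,\cdot),w(x))\in\R^{X_0}\times\R$ on $\Z^d$. It is coupled to the fermions through
\[
h_x[F]=\tau_x\big(\gamma_{\theta(x,\cdot)}(h)+w(x)n_0\big).
\]
For $r\in\R^d$ and $\epsi\ge0$ let $F^{\epsi,r}$ be the configuration
\[
\theta^{\epsi,r}(x,y)=\int_0^1y\cdot A(r+\epsi x+s\epsi y)\,ds,\qquad w^{\epsi,r}(x)=W(r+\epsi x),
\]
and let $F^\epsi=F^{\epsi,0}$. The Hamiltonian on $\cH$ is
\[
H^\epsi=H_0+\sum_x\big(h_x[F^\epsi]-h_x[0]\big),
\]
where the sum has $O(\epsi^{-d})$ nonzero terms. This includes \eqref{typical}.

The classical system has phase space $\R^d\times\T^d$ and Hamiltonian
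\[
\hcl(r,k)=E(k-qA(r))+qW(r).
\]
In terms of $\kappa=k-qA(r)$ its equations of motion are \eqref{scl}. Fix $T>0$ and a cutoff $a_0\in C_c^\infty(\R^d\times\T^d)$ such that the orbits starting in $\operatorname{supp}a_0$ keep $\kappa\in\cK$ for $0\le t\le T$. Choose $\cK'$ as in Lemma \ref{frame} and an open ball $\mathcal R\subset\R^d$ such that these orbits stay in
\[
Z=\{(r,k):r\in\mathcal R,\ k-qA(r)\in\cK'\}.
\]
Let $\eta\in C_c^\infty(\R^d)$ be real and equal to one on $\mathcal R$. With $E$ extended as in Lemma \ref{frame}, $\hcl$ has a global flow $\Phi_t(r,k)=(r_t,k_t)$. For a function $o$ on $\T^d$ we write $o^A(r,k)=o(k-qA(r))$.

Let $\mathfrak S$ be the set of $\epsi$-dependent $m\times m$ matrix functions on $\R^d\times\T^d$ all of whose derivatives are bounded uniformly in $\epsi$. They are quantized on $\ell^2(\Z^d;\mathbb C^m)$ by
\[
(\Op(a)f)(x)=\sum_y\check a(\epsi y,x-y)f(y).
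\]
We call $f$ {\em admissible} if $f=\Op(a_0)f_0$ with $\|f_0\|\le1$.

\begin{Rem}
All estimates are for small $\epsi$ and are uniform in $t\in[0,T]$ and in admissible $f$. By $O(\epsi^\infty)$ we mean $O(\epsi^n)$ for every $n$.
\end{Rem}

\begin{The}\label{MT1}
Let $(\mathrm{C_{gap}})$, $(\mathrm{C_{band}})$ and $(\mathrm{C_{ex}})$ hold, and let $\Omega^\epsi$ be the polarized ground state of Theorem \ref{MT2} below. There is a linear map $J^\epsi:\ell^2(\Z^d;\mathbb C^m)\to\cH$ such that, for admissible $f$,
\begin{align}
J^\epsi f&=\sum_x\eta(\epsi x)\,\tau_x\gamma_{A(\epsi x)}(\bB)f(x)\,\Omega^\epsi+O(\epsi),\label{J0}\\
\|J^\epsi f\|^2&=\langle f,\Op(\Pi^A)f\rangle+O(\epsi),\label{Jnorm}
\end{align}
and such that $\psi_t=e^{-itH^\epsi/\epsi}J^\epsi f$ satisfies, for every $\phi\in C_c^\infty(\R^d)$,
\[
\sum_x\phi(\epsi x)\,\big\langle\psi_t,\big(n_x-\langle\Omega^\epsi,n_x\Omega^\epsi\rangle\big)\psi_t\big\rangle
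=q\,\big\langle f,\Op\big(\phi(r_t)\,\Pi^A\big)f\big\rangle+O(\epsi).
\]
\end{The}

Thus the excess charge is transported by the flow \eqref{scl}. The proof has three steps. The first concerns the sea alone and does not use ($\mathrm{C_{band}}$).

\begin{The}\label{MT2}
There are neutral unitaries $U^\epsi\in\fA$ and real numbers $\mathcal E^\epsi$ such that $\Omega^\epsi=U^\epsi\Omega$ satisfies
\[
\|(H^\epsi-\mathcal E^\epsi)\Omega^\epsi\|=O(\epsi^\infty).
\]
Moreover, $\langle\Omega^\epsi,\tau_x\gamma_{A(\epsi x)}(O)\Omega^\epsi\rangle=\omega(O)+O(\epsi)$ for every $O\in\cA$, uniformly in $x$.
\end{The}

In the second step we compare the many-body dynamics with a one-particle dynamics whose leading order is given by the Peierls substitution.

\begin{The}\label{MT3}
For every $n$ there are operators $\mathsf a^*(f)\in\fA$, linear in $f$, and a symbol $\heff\in\hcl+\epsi\mathfrak S$ with the following property. The map $J^\epsi f=\mathsf a^*(f)\Omega^\epsi$ satisfies \eqref{J0} and \eqref{Jnorm}, and with $V(t)=e^{-it\Op(\heff)/\epsi}$,
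\[
\big\|e^{-it(H^\epsi-\mathcal E^\epsi)/\epsi}J^\epsi f-J^\epsi V(t)f\big\|\le C\epsi^n
\]
for all admissible $f$.
\end{The}

The third step is to evaluate observables. Let $O\in\fA_{X_0}$ be neutral, which is no restriction on its support since $X_0$ may be enlarged. Its gauge covariant density, tested with $\phi$, is
\[
O^\epsi(\phi)=\sum_z\phi(\epsi z)\,\tau_z\gamma_{\theta^{\epsi,0}(z,\cdot)}(O).
\]
We write ${:}O^\epsi(\phi){:}$ for this operator minus its expectation in $\Omega^\epsi$. Define a smooth matrix $\mathbf o(k)$ by
\[
\check{\mathbf o}(x)_{ij}=\sum_z\mathsf m(\tau_xB_i,\tau_zO,B_j).
\]
We say that $O$ {\em has the symbol} $o\in C^\infty(\T^d)$ if $\mathbf o=o\,\Pi$ on $\cK'$. By Lemma \ref{cluster}(iii), $n_0$ has the symbol $q$ and $h$ has the symbol $E$. For a band of multiplicity one every $O$ has a symbol, as shown in Section \ref{s7}.

\begin{The}\label{MT4}
Let $J^\epsi$ be as in Theorem \ref{MT3} with $n\ge d+1$. Let $O$ have the symbol $o$, and put $a(r,k)=\phi(r)o^A(r,k)$. Then, for admissible $f$,
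\[
\big\langle\psi_t,{:}O^\epsi(\phi){:}\,\psi_t\big\rangle=\big\langle f,\Op\big((a\circ\Phi_t)\,\Pi^A\big)f\big\rangle+O(\epsi).
\]
\end{The}

Theorem \ref{MT1} is the case $O=n_0$. Several carriers move independently as long as they do not meet.

\begin{The}\label{MT5}
Consider $M$ bands satisfying $(\mathrm{C_{band}})$, not necessarily distinct, with cutoffs $a_{0,j}$ and flows $\Phi_{j,t}$. Suppose that for each $t\in[0,T]$ the sets $\Phi_{j,t}(\operatorname{supp}a_{0,j})$ have pairwise disjoint projections onto $\R^d$. For every $n$ the objects of Theorem \ref{MT3} can be chosen such that, for admissible $f_j$,
\[
e^{-it(H^\epsi-\mathcal E^\epsi)/\epsi}\prod_{j=1}^M\mathsf a_j^*(f_j)\,\Omega^\epsi=\prod_{j=1}^M\mathsf a_j^*(V_j(t)f_j)\,\Omega^\epsi+O(\epsi^n).
\]
The norm of the left side is $\prod_j\|J_j^\epsi f_j\|+O(\epsi^\infty)$.
\end{The}

Finally we verify the spectral conditions for weak interactions. Let $h=h_{\rm f}+gv$, where $v\in\fA_{X_0}$ is neutral and self-adjoint. The term $h_{\rm f}$ is quadratic, and its Bloch Hamiltonian $\mathfrak h(k)$ is assumed to be invertible for all $k$. Let $e_+$ and $e_-$ be the distances from $0$ to the positive and to the negative spectrum of $\mathfrak h$.

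\begin{The}\label{MT6}
Let $\cK\subset\T^d$ be open. Suppose that on a neighborhood of $\overline\cK$ there is a continuous simple eigenvalue $e(k)$ of $\mathfrak h(k)$ with $0<e(k)<2e_++e_-$. Then for small $|g|$ there is a state satisfying $(\mathrm{C_{gap}})$, and $(\mathrm{C_{band}})$ holds on $\cK$ with $q=1$, multiplicity one, and $E=e+O(g)$.
\end{The}

The upper bound on $e(k)$ keeps the carrier below the threshold for creating an electron-hole pair. It always holds near the bottom of the conduction band. Holes are covered by exchanging $c$ and $c^*$.

\section{Semiclassical distributions}\label{s4}

Let $f^\epsi$ be admissible and let $\psi_0=J^\epsi f^\epsi$ have norm one. Along a subsequence, $\langle f^\epsi,\Op(a\Pi^A)f^\epsi\rangle$ converges for all scalar $a\in C_c^\infty$ to $\int a\,d\mu$, where $\mu$ is a probability measure on phase space. Its image $\mu_t$ under $\Phi_t$ solves weakly the collisionless Boltzmann equation
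\[
\partial_t\mu_t+\nabla_k\hcl\cdot\nabla_r\mu_t-\nabla_r\hcl\cdot\nabla_k\mu_t=0 .
\]
By Theorem \ref{MT4}, the excess density of an observable with symbol $o$ converges, as a distribution in the macroscopic variable $r$, to the position marginal of $o^A\mu_t$.

As an example let $a_0=1$ near $(r_0,k_0)$, let $\xi$ be a unit vector in the range of $\Pi^A(r_0,k_0)$, and let
\[
f_0(x)=C_\epsi\,e^{ik_0\cdot x-|\epsi x-r_0|^2/2\epsi}\,\xi
\]
be normalized. Then $\mu$ is the point mass at $(r_0,k_0)$. At time $t/\epsi$ the excess charge density converges to $q\,\delta(r-r(t))$ and the excess density of $h$ to $E(\kappa(t))\,\delta(r-r(t))$, where $(r(t),\kappa(t))$ solves \eqref{scl}. So the interaction changes the dispersion relation, but it does not change the charge on which the Lorentz force acts.

\section{The polarized ground state}\label{s5}

We first allow any family $h_x[F]=\tau_x\mathsf h(F(x))$. Here $F:\Z^d\to\R^s$ is bounded, and $\mathsf h$ is a smooth map into the neutral self-adjoint part of $\fA_{X_0}$ with $\mathsf h(0)=h$. Let $L^F$ and $\alpha_t^F$ be the corresponding derivation and dynamics. If $F$ has finite support, we put $H[F]=H_0+\sum_x(h_x[F]-h_x[0])$.

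Fix a real even Schwartz function $u$ with $\int u=1$ whose Fourier transform is supported in $(-\Delta/2,\Delta/2)$. Define
\[
\cD^FO=\int u(t)\,\alpha_t^F(O)\,dt,\qquad\cI^FO=-\int u(t)\int_0^t\alpha_s^F(O)\,ds\,dt .
\]
Then
\begin{equation}\label{split}
O=\cD^FO+iL^F\cI^FO .
\end{equation}
This is the splitting into a diagonal part and a commutator. To remove the commutator we switch on the fields along $\lambda F$, $0\le\lambda\le1$. Let
\[
\dot h_x(\lambda)=\partial_\lambda h_x[\lambda F],\qquad K_x(\lambda)=-\cI^{\lambda F}\dot h_x(\lambda).
\]
By (LR), $K(\lambda)$ is an interaction. Define the automorphisms $\beta^F_\lambda$ by
\[
\partial_\lambda\beta_\lambda^F(B)=-i\beta_\lambda^F([K(\lambda),B]),\qquad\beta_0^F={\rm id},
\]
and put $\beta^F=\beta_1^F$ and $\tilde L^F=\beta^FL^F(\beta^F)^{-1}$.

If $F$ has finite support, then $K(\lambda)=\sum_xK_x(\lambda)$ is an element of $\cA_0$. In this case $\beta_\lambda^F(B)=U_\lambda^*BU_\lambda$, where $\partial_\lambda U_\lambda=iK(\lambda)U_\lambda$ and $U_0=1$. Differentiating and using \eqref{split}, we obtain
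\begin{equation}\label{diag}
U_\lambda^*H[\lambda F]U_\lambda=H_0+\sum_xD_x(\lambda),\qquad
D_x(\lambda)=\int_0^\lambda\beta_\mu^F\cD^{\mu F}\dot h_x(\mu)\,d\mu .
\end{equation}
No gap has been used so far. The next lemma shows that all these objects depend on $F$ smoothly and locally. Put $|F|_{x,n}=\sup_y\langle y-x\rangle^{-n}|F(y)|$.

\begin{Lem}\label{tame}
Let $\mathsf T^F$ be a product of maps of the form $L^F$, $\cD^{\lambda F}$, $\cI^{\lambda F}$ and $(\beta_\lambda^F)^{\pm1}$. For $B\in\cA$ the map $F\mapsto\mathsf T^FB$ is smooth on $\ell^\infty$. For all $l,n\ge0$ there are $n'$ and $C$ such that its derivatives in the directions $F_1,\dots,F_l$ satisfy
\begin{equation}\label{tamebd}
\|\partial_{F_1}\cdots\partial_{F_l}\mathsf T^FB\|_{x,n}\le C\|B\|_{x,n'}\prod_{i=1}^l|F_i|_{x,n},
\end{equation}
uniformly in $x$, in $\lambda$, and for $F$ in bounded sets.
\end{Lem}
\begin{proof}
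The property is stable under products, by the Leibniz rule and because $|F|_{x,n}$ decreases with $n$. Let $\Psi[F]$ be an interaction with
\begin{equation}\label{tameint}
\|\partial_{F_1}\cdots\partial_{F_l}\Psi_y[F]\|_{y,n}\le C_{l,n}\prod_i|F_i|_{y,n}\qquad\text{for all }l,n.
\end{equation}
We have $|F_i|_{y,n''}\le\langle x-y\rangle^n|F_i|_{x,n}$ for $n''\ge n$, and \eqref{comm} absorbs any power of $\langle x-y\rangle$. Hence $B\mapsto[\Psi[F],B]$ satisfies \eqref{tamebd}. This applies to $L^F$.

For the dynamics generated by $\Psi[F]$, the case $l=0$ is (LR). Derivatives are given by Duhamel's formula, which for $\alpha_t^F$ reads
\[
\partial_{F_1}\alpha_t^F(B)=i\int_0^t\alpha_s^F\Big(\sum_y\big[\partial_{F_1}h_y[F],\alpha_{t-s}^F(B)\big]\Big)ds .
\]
Induction on $l$ gives \eqref{tamebd} for $\alpha_t^F$, with $C$ polynomial in $t$. Integration against $u$ gives it for $\cD$ and $\cI$. Therefore $K(\lambda)$ satisfies \eqref{tameint}, and the same induction applies to $\beta_\lambda^F$ and its inverse.
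\end{proof}

In the presence of a gap the construction is exact \cite{HW,BMNS}. We include the short proof.

\begin{Lem}\label{exact}
Let $F$ have finite support. Suppose that for $0\le\mu\le\lambda$ the bottom of the spectrum of $H[\mu F]$ is a simple eigenvalue with a gap of at least $\Delta/2$. Then $U_\lambda\Omega$ is the ground state of $H[\lambda F]$, and $\Omega$ is an eigenvector of $\beta_\lambda^F\cD^{\lambda F}O$ for every $O\in\cA$.
\end{Lem}
\begin{proof}
Let $G$ be the ground state projection of $H=H[\mu F]$. By the choice of $u$, $\cD^{\mu F}O$ commutes with $G$ for every $O$. Differentiating $[H,G]=0$ in $\mu$ and using \eqref{split}, we get
\[
[H,\dot G]=-[\dot H,G]=[H,i[K,G]].
\]
Both $\dot G$ and $i[K,G]$ are off-diagonal with respect to $G$, so the gap implies $\dot G=i[K,G]$. Hence $G=U_\mu|\Omega\rangle\langle\Omega|U_\mu^*$, and both claims follow.
\end{proof}

We return to the electromagnetic coupling. For a Lipschitz function $\chi$ let $F^\chi$ be the {\em pure gauge} $\theta(x,y)=\chi(x+y)-\chi(x)$, $w=0$. Since $h$ is neutral, $h_x[\lambda F^\chi]=\gamma_{\lambda\chi}(\tau_xh)$. If $\chi$ has finite support, then
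\begin{equation}\label{gauge}
H[\lambda F^\chi]=e^{i\lambda Q}H_0e^{-i\lambda Q},\qquad Q=\sum_y\chi(y)n_y .
\end{equation}
Let $F^{a}$ be the pure gauge with $\chi(y)=a\cdot y$. We write $F+w_0$ for the configuration obtained by adding the constant $w_0$ to $w$. Thus $F^{0,r}=F^{A(r)}+W(r)$.

\begin{Lem}\label{const}
{\rm(i)} $\beta_\lambda^{F+w_0}=\beta_\lambda^F$, and $\cD^{F+w_0}=\cD^F$ on $\cA_0$.

{\rm(ii)} The automorphisms $\sigma_a=\beta^{F^a}\gamma_a$ and their inverses act on $\cA$ and depend smoothly on $a$. They satisfy $\omega\circ\sigma_a=\omega$ and, on $\cA_q$,
\begin{equation}\label{sigma}
\sigma_a\tau_x=e^{iqa\cdot x}\tau_x\sigma_a,\qquad\tilde L^{F^a+w_0}\sigma_a=\sigma_a(L+qw_0).
\end{equation}
In particular $\sigma_a(B\star o)=\sigma_a(B)\star o(\cdot-qa)$.
\end{Lem}
\begin{proof}
Adding $w_0$ multiplies $\alpha_t^F$ by a constant gauge transformation, which does not affect neutral operators. So $\cD$ and $\cI$ are unchanged on $\cA_0$, and $K_x$ changes by $-w_0\cI^{\lambda F}n_x$. For $B$ of charge $q'$,
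\[
\sum_x[\cI^{\lambda F}n_x,B]=-q'B\int t\,u(t)\,dt=0,
\]
because the dynamics conserves charge and $u$ is even. This proves (i).

Smoothness in (ii) follows from Lemma \ref{tame} and from $\partial_{a_j}\gamma_a(B)=i\sum_yy_j[n_y,\gamma_a(B)]$. The automorphism $\beta^{F^a}$ commutes with translations, and on $\cA_q$ we have $\gamma_a\tau_x=e^{iqa\cdot x}\tau_x\gamma_a$ and $L^{F^a+w_0}\gamma_a=\gamma_a(L+qw_0)$. This gives \eqref{sigma}.

Take $\varphi\in C_c^\infty(\R^d)$ equal to one on the ball of radius $2$, and let $\chi(y)=(a\cdot y)\varphi(y/R)$. The configurations $F^\chi$ are bounded uniformly in $R$. By \eqref{gauge} and Lemma \ref{exact}, $U_1\Omega$ is a multiple of $e^{iQ}\Omega$, that is, $\omega\circ\beta^{F^\chi}\gamma_\chi=\omega$. Let $R\to\infty$. Since $|F^\chi-F^a|_{0,1}\to0$, Lemma \ref{tame} gives $\omega\circ\sigma_a=\omega$.
\end{proof}

Translation covariance gives $\mathsf T^{F^\epsi}\tau_x=\tau_x\mathsf T^{F^{\epsi,\epsi x}}$. The derivatives $\partial_r^\alpha F^{\epsi,r}$ are uniformly bounded, and $|\partial_r^\alpha(F^{\epsi,r}-F^{0,r})|_{0,1}\le C_\alpha\epsi$. Hence, by Lemma \ref{tame},
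\begin{equation}\label{freeze}
\big\|\partial_r^\alpha\big(\mathsf T^{F^{\epsi,r}}-\mathsf T^{F^{0,r}}\big)B\big\|_{0,n}\le C\epsi\|B\|_{0,n'} .
\end{equation}

\begin{proof}[Proof of Theorem \ref{MT2}]
Let $U^\epsi$ be the unitary $U_1$ for $F=F^\epsi$, and let $\mathcal E^\epsi=\sum_x\omega(D_x(1))$. The statement on local expectations follows from \eqref{freeze} and Lemma \ref{const}.

The sum in \eqref{diag} has $O(\epsi^{-d})$ nonzero terms. It therefore suffices to prove that
\begin{equation}\label{term}
\big\|(1-|\Omega\rangle\langle\Omega|)\,\big(\beta_\lambda^{F^\epsi}\cD^{\lambda F^\epsi}O\big)\Omega\big\|=O(\epsi^\infty)\|O\|
\end{equation}
for neutral $O\in\fA_{x+X_0}$, uniformly in $x$ and $\lambda$.

Fix $x$, and put $r=\epsi x$ and $R=\epsi^{-1/(2d+2)}$. With $\varphi$ as in the last proof, let $\chi(y)=A(r)\cdot(y-x)\,\varphi((y-x)/R)$. Define a configuration of finite support by
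\[
F'(y)=\begin{cases}(F^\epsi-W(r))(y),&|y-x|\le R,\\ F^\chi(y),&|y-x|>R.\end{cases}
\]
It differs from $F^\chi$ at $O(R^d)$ sites, and at each of them by $O(\epsi R)$. Thus
\[
\|H[\mu F']-H[\mu F^\chi]\|\le C\epsi R^{d+1}=C\epsi^{1/2},\qquad0\le\mu\le1 .
\]
By \eqref{gauge}, $F'$ satisfies the hypothesis of Lemma \ref{exact} for small $\epsi$. So $\Omega$ is an exact eigenvector of $\beta_\lambda^{F'}\cD^{\lambda F'}O$.

On the other hand, $|F^\epsi-W(r)-F'|_{x,n}\le CR^{-n}$. By Lemmas \ref{const}(i) and \ref{tame},
\[
\big\|\beta_\lambda^{F^\epsi}\cD^{\lambda F^\epsi}O-\beta_\lambda^{F'}\cD^{\lambda F'}O\big\|\le C_nR^{-n}\|O\|
\]
for every $n$. This proves \eqref{term}.
\end{proof}

\section{Convergence of the unitary groups}\label{s6}

We work with $\tilde H=U^{\epsi*}(H^\epsi-\mathcal E^\epsi)U^\epsi$. It satisfies $\tilde H\Omega=O(\epsi^\infty)$ and $[\tilde H,B]=\tilde L^{F^\epsi}B$. The carrier will be created by an operator whose shape depends slowly on its position.

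Let $\mathfrak B$ be the set of $\epsi$-dependent rows $b(r)\in\cA_q^m$ which are bounded in the Schwartz space $\mathcal S(\R^d;\cA_q^m)$. For symbols, $O(\epsi^n)$ means $\epsi^n$ times an element of $\mathfrak B$ or of $\mathfrak S$. For $b\in\mathfrak B$ define
\[
b[f]=\sum_x\tau_x\big(b(\epsi x)\big)f(x)\in\cA_q,\qquad I_bf=b[f]\,\Omega .
\]
The Cauchy--Schwarz inequality, and Lemma \ref{cluster}(ii) with Schur's test, give
\begin{equation}\label{norms}
\|b[f]\|\le C\epsi^{-d/2}\|f\|,\qquad\|I_b\|\le C .
\end{equation}

The many-body Hamiltonian acts on such operators by
\begin{equation}\label{left}
[\tilde H,b[f]]=(\tilde L^\epsi b)[f],\qquad(\tilde L^\epsi b)(r)=\tilde L^{F^{\epsi,r}}b(r).
\end{equation}
By Lemma \ref{tame} and \eqref{freeze}, $\tilde L^\epsi b\in\mathfrak B$ and $\tilde L^\epsi b=\tilde L^0b+O(\epsi)$. One-particle operators act by
\[
b[\Op(a)f]=(b\sharp a)[f],\qquad(b\sharp a)(r)=\sum_z\tau_z\big(b(r+\epsi z)\big)\check a(r,z).
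\]
Since $\check a(r,z)$ decays rapidly in $z$, Taylor's formula gives
\begin{equation}\label{taylor}
b\sharp a=\sum_{|\alpha|<n}\frac{\epsi^{|\alpha|}}{\alpha!}\,\partial_r^\alpha b\star(i\partial_k)^\alpha a+O(\epsi^n),
\end{equation}
where $\star$ is taken at fixed $r$.

We say that $e\in\mathfrak B$ {\em vanishes on} $Z$ if $a(r,\bk)e(r)\Omega=0$ for all $r$ and all scalar $a\in C_c^\infty(Z)$. Differentiating this identity shows that the derivatives of $e$ vanish on $Z$ as well. Then all the terms of the sum in \eqref{taylor} annihilate $\Omega$, and
\begin{equation}\label{negl}
\|I_e\Op(a)\|=O(\epsi^\infty)\qquad\text{for scalar }a\in C_c^\infty(Z).
\end{equation}
By Lemma \ref{const}, $e(r)=\sigma_{A(r)}Y(r)$ vanishes on $Z$ if $1_{\cK'}(\bk)Y(r)\Omega=0$ for all $r\in\mathcal R$.

Let $b_0(r)=\eta(r)\sigma_{A(r)}\bB$. We correct it order by order, as one does for a single particle in \cite{PST}.

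\begin{Lem}\label{rec}
For every $N\ge1$ there are $b=b_0+O(\epsi)$ and $\heff=\hcl+O(\epsi)$ such that
\[
\tilde L^\epsi b-b\sharp\heff=\epsi^Ne+e'
\]
with $e,e'\in\mathfrak B$ and $e'$ vanishing on $Z$.
\end{Lem}
\begin{proof}
By \eqref{sigma}, every $Y\in\cA_q$ satisfies
\begin{equation}\label{lead}
\tilde L^{F^{0,r}}\sigma_{A(r)}Y-(\sigma_{A(r)}Y)\star\hcl(r,\cdot)=\sigma_{A(r)}(LY-Y\star E).
\end{equation}
For $Y=B_j$ the right side annihilates $\Omega$, by Lemma \ref{frame}(i). This proves the claim for $N=1$, with $b=b_0$ and $\heff=\hcl$.

Suppose the claim holds for $N$. Put $Y(r)=\sigma_{A(r)}^{-1}e(r)$ and, with $\mathsf R$ and $\rho$ applied to each entry of this row,
\[
b'(r)=-\sigma_{A(r)}\mathsf RY(r),\qquad s(r,k)=\rho(Y(r))(k-qA(r)).
\]
Then $b'\in\mathfrak B$ and $s\in\mathfrak S$. Replace $b$ by $b+\epsi^Nb'$ and $\heff$ by $\heff+\epsi^Ns$. By \eqref{freeze} and \eqref{taylor}, the new remainder is
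\[
e'+\epsi^N\big(e+\tilde L^0b'-b'\star\hcl-b_0\star s\big)+O(\epsi^{N+1}).
\]
By \eqref{lead}, the bracket equals
\[
\sigma_{A(r)}\big(Y-L\mathsf RY+(\mathsf RY)\star E-\eta\,\bB\star\rho(Y)\big).
\]
It vanishes on $Z$ by \eqref{division}, since $\eta=1$ on $\mathcal R$.
\end{proof}

The operators $\Op(a)$ form the usual semiclassical calculus on $\T^d$, with $r=i\epsi\nabla_k$ \cite{Zw}. The operator $\Op(\heff)$ need not be self-adjoint, but its principal symbol is real and scalar. This is enough for Egorov's theorem.

\begin{Lem}\label{egorov}
For $|t|\le T$ we have $\|V(t)\|\le C$, and for scalar $a\in\mathfrak S$,
\[
\Op(a)V(t)=V(t)\Op(a\circ\Phi_t)+O(\epsi).
\]
If $a\in\mathfrak S$ vanishes on a neighborhood of $\Phi_t(\operatorname{supp}a_0)$, then $\Op(a)V(t)\Op(a_0)=O(\epsi^\infty)$. This is uniform in $t$ for neighborhoods of a fixed size and $a$ in bounded sets.
\end{Lem}
\begin{proof}
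The first claim follows from $\Op(\heff)-\Op(\heff)^*=O(\epsi)$. For scalar $a$ put $a_t=a\circ\Phi_{-t}$. The product rule gives
\[
\frac d{dt}V(-t)\Op(a_t)V(t)=\epsi\,V(-t)\Op(s_t)V(t)+O(\epsi^\infty),
\]
where $s_t\in\mathfrak S$ is supported in $\operatorname{supp}a_t$. Integration gives the second claim.

Suppose the last claim is known with error $O(\epsi^l)$, which is trivial for $l=0$. Let $a$ be scalar and vanish near $\operatorname{supp}a_0$. Multiply the identity above by $\Op(a_0)$ from the right and integrate. This gives $\Op(a_t)V(t)\Op(a_0)=O(\epsi^{l+1})$. For any symbol $\tilde a$ vanishing near $\Phi_t(\operatorname{supp}a_0)$ we can choose $a$ with $a_t=1$ near $\operatorname{supp}\tilde a$. Then $\Op(\tilde a)=\Op(\tilde a)\Op(a_t)+O(\epsi^\infty)$, and the induction is complete.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT3}]
Take $b$ and $\heff$ from Lemma \ref{rec} with $N\ge n+1$. Define $\mathsf a^*(f)=U^\epsi b[f]U^{\epsi*}$, so that $J^\epsi=U^\epsi I_b$.

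The sum in \eqref{J0} equals $U^\epsi I_{\tilde b}f$ with $\tilde b(r)=\eta(r)\beta^{F^{\epsi,r}}\gamma_{A(r)}\bB$. By \eqref{freeze} and Lemma \ref{const}(i), $\tilde b=b_0+O(\epsi)$, so \eqref{J0} follows from \eqref{norms}. The formula \eqref{Jnorm} is contained in Lemma \ref{compress} below, whose proof uses only $b=b_0+O(\epsi)$.

Let $f_t=V(t)f$. By \eqref{left},
\[
\mathsf E(t):=[\tilde H,b[f_t]]-i\epsi\,\partial_tb[f_t]=(\epsi^Ne+e')[f_t].
\]
Choose $a_1\in C_c^\infty(Z)$ equal to one near all the sets $\Phi_t(\operatorname{supp}a_0)$, $0\le t\le T$. By Lemma \ref{egorov}, $f_t=\Op(a_1)f_t+O(\epsi^\infty)$. So \eqref{norms} and \eqref{negl} give
\begin{equation}\label{resid}
\|\mathsf E(t)\Omega\|\le C\epsi^N .
\end{equation}
By Theorem \ref{MT2} and \eqref{norms}, $b[f_t]\tilde H\Omega=O(\epsi^\infty)$. Hence $(\tilde H-i\epsi\partial_t)I_bf_t=O(\epsi^N)$, and Duhamel's formula bounds the error in the theorem by $C\epsi^{N-1}$.
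\end{proof}

\begin{proof}[Proof of Theorem \ref{MT5}]
Let $Y_j=b_j[V_j(t)f_j]$, and let $\mathsf E_j$ be as in the last proof. Both have norm $O(\epsi^{-d/2})$. By Lemma \ref{egorov}, $V_j(t)f_j$ is $O(\epsi^\infty)$ at macroscopic distance from the projection of $\Phi_{j,t}(\operatorname{supp}a_{0,j})$. Up to $O(\epsi^\infty)$ in norm, the operators with different indices are therefore supported in regions at mutual distance of order $\epsi^{-1}$, and they commute or anticommute. It follows that
\[
(\tilde H-i\epsi\partial_t)\,Y_1\cdots Y_M\Omega=\sum_j\pm\Big(\prod_{i\ne j}Y_i\Big)\mathsf E_j\Omega+O(\epsi^\infty).
\]
By \eqref{resid} this is $O(\epsi^{N-Md/2})$. Take $N\geq n+1+Md/2$ and apply Duhamel's formula.

At $t=0$ the squared norm is $\omega(\prod_jY_j^*Y_j)+O(\epsi^\infty)$. Apply \eqref{flat} with $B=Y_1^*Y_1$. By \eqref{filter} and the Leibniz rule, $B^\flat$ is an integral of products of two operators which, by (LR), are localized like $Y_1$. So $B^\flat$ commutes with the remaining factors up to $O(\epsi^\infty)$. Repeating this argument factorizes the expectation.
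\end{proof}

\section{Semiclassical equations of motion for local observables}\label{s7}

Although ${:}O^\epsi(\phi){:}$ may have norm of order $\epsi^{-d}$, its compression to the carrier states is a bounded semiclassical operator.

\begin{Lem}\label{compress}
In operator norm,
\[
J^{\epsi*}J^\epsi=\Op(\eta^2\Pi^A)+O(\epsi),\qquad
J^{\epsi*}\,{:}O^\epsi(\phi){:}\,J^\epsi=\Op(\eta^2\phi\,\mathbf o^A)+O(\epsi).
\]
Moreover, $\mathbf o=\Pi\,\mathbf o\,\Pi$ on $\cK'$.
\end{Lem}
\begin{proof}
The kernel of the second operator, with indices $(x,i)$ and $(y,j)$, is
\[
\sum_z\phi(\epsi z)\,\mathsf m\big(\tau_xb_i(\epsi x),\tau_z\tilde O(\epsi z),\tau_yb_j(\epsi y)\big),
\]
where $\tilde O(r)=\beta^{F^{\epsi,r}}\gamma_{\theta^{\epsi,r}(0,\cdot)}(O)$. By \eqref{freeze}, $\tilde O(r)=\sigma_{A(r)}O+O(\epsi)$ in $\cA$.

We replace $b$ by $b_0$ and $\tilde O$ by $\sigma_AO$, and we evaluate all slowly varying coefficients at $r=\epsi y$. By Lemma \ref{cluster}(ii) the error is $O(\epsi\langle x-y\rangle^{-d-1})$, which defines an operator of norm $O(\epsi)$. By \eqref{sigma} and $\omega\circ\sigma_a=\omega$, the resulting kernel is
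\[
\eta(r)^2\phi(r)\,e^{iqA(r)\cdot(x-y)}\sum_z\mathsf m(\tau_xB_i,\tau_zO,\tau_yB_j).
\]
The sum is $\check{\mathbf o}(x-y)_{ij}$, so this is the kernel of $\Op(\eta^2\phi\,\mathbf o^A)$. The first formula follows in the same way from $\omega(\tau_x(B_i)^*B_j)=\check\Pi(x)_{ij}$.

For $\zeta\in C_c^\infty(\cK')$ the row $\bB\star\zeta(1-\Pi)$ annihilates $\Omega$, by Lemma \ref{frame}(i). Since $\mathsf m(B,O,B')$ depends on $B,B'$ only through $B\Omega$ and $B'\Omega$, we get $\mathbf o\,\zeta(1-\Pi)=0$ and $\zeta(1-\Pi)\,\mathbf o=0$.
\end{proof}

In particular, for multiplicity one every $O$ has the symbol $o=\operatorname{tr}\mathbf o$.

\begin{proof}[Proof of Theorems \ref{MT4} and \ref{MT1}]
Since $\|{:}O^\epsi(\phi){:}\|\le C\epsi^{-d}$ and $n\ge d+1$, Theorem \ref{MT3} allows us to replace $\psi_t$ by $J^\epsi V(t)f$ at the cost of $O(\epsi)$. On $Z$ we have $\phi\,\mathbf o^A=\Pi^Aa$. By Lemma \ref{compress} and the last claim of Lemma \ref{egorov},
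\[
\langle\psi_t,{:}O^\epsi(\phi){:}\,\psi_t\rangle=\langle J^\epsi V(t)f,J^\epsi\Op(a)V(t)f\rangle+O(\epsi).
\]
Write $f=\Op(a_0)f_0$ and put $f'=\Op(a_0)\Op(a\circ\Phi_t)f_0$. This is a bounded multiple of an admissible function, and $f'=\Op(a\circ\Phi_t)f+O(\epsi)$. By Lemma \ref{egorov} the right side above equals $\langle J^\epsi V(t)f,J^\epsi V(t)f'\rangle+O(\epsi)$.

By Theorem \ref{MT3} and the unitarity of the many-body dynamics, this is $\langle J^\epsi f,J^\epsi f'\rangle+O(\epsi)$. Lemma \ref{compress} and the product rule now give the claim, because $\eta=1$ on $\operatorname{supp}a_0$. Theorem \ref{MT1} follows with $O=n_0$.
\end{proof}

\section{Weakly interacting insulators}\label{s8}

Let $\omega_{\rm f}$ be the quasi-free ground state for $g=0$, with GNS vector $\Omega_{\rm f}$, derivation $L_{\rm f}$ and Hamiltonian $H_{\rm f}$. It satisfies ($\mathrm{C_{gap}}$) with $\Delta_{\rm f}=\min(e_+,e_-)$. The stability of this gap is known \cite{Has,DS}. We also need the band, and we obtain both from a relative bound in the spirit of \cite{BHM}, using the doubling trick of \cite{Has}.

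\begin{Lem}\label{rel}
There are $n$ and $C$ such that every interaction $D$ with $D_x\Omega_{\rm f}=0$ for all $x$ satisfies
\[
\sum_x|\langle\xi,D_x\xi\rangle|\le C\sup_x\|D_x\|_{x,n}\,\langle\xi,H_{\rm f}\xi\rangle .
\]
\end{Lem}
\begin{proof}
Let $p_\pm$ be the positive and negative spectral projections of $\mathfrak h$. They have exponentially decaying kernels. Add a second copy $c'$ of the fermions, in the state $\Omega'$ in which the range of $p_+$ is filled and that of $p_-$ is empty. The operators
\[
d=p_+c+p_-c',\qquad d'=p_-c+p_+c'
\]
satisfy the canonical anticommutation relations. The vector $\Omega_{\rm f}\otimes\Omega'$ is annihilated by all $d_{y,j}$ and $d'^*_{y,j}$, so it is a product state in these variables. Put $N_y=\sum_j(d^*_{y,j}d_{y,j}+d'_{y,j}d'^*_{y,j})$. Then $\sum_yN_y$ counts the excitations in both copies, and its expectation in $\xi\otimes\Omega'$ is at most $\langle\xi,H_{\rm f}\xi\rangle/\Delta_{\rm f}$.

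The change of variables is a self-adjoint one-particle unitary $\mathsf u=e^{i\pi(1-\mathsf u)/2}$. It is thus generated by an exponentially decaying quadratic interaction. By (LR), the norms of $D_x$ in the new variables are controlled by those in the old ones.

Let $D_x^R$ be the conditional expectation of $D_x$ onto the ball of radius $R$ about $x$ in the new variables, taken in the product state outside the ball, and let $D_x^{-1}=0$. Each $D_x^R$ is even and self-adjoint, and it annihilates $\Omega_{\rm f}\otimes\Omega'$. Hence
\[
\pm(D_x^R-D_x^{R-1})\le\|D_x^R-D_x^{R-1}\|\sum_{|y-x|\le R}N_y .
\]
For large $n$ the norm on the right is at most $C(1+R)^{-d-2}\|D_x\|_{x,n}$. Sum over $R\ge0$ and over $x$.
\end{proof}

\begin{proof}[Proof of Theorem \ref{MT6}]
We apply the first part of Section \ref{s5} to the state $\omega_{\rm f}$, with $\mathsf h(s)=h_{\rm f}+sv$ and $F=g1_\Lambda$ for a finite set $\Lambda$. The terms in \eqref{diag} satisfy $\|D_x(\lambda)\|_{x,n}\le C_n|g|$, uniformly in $\Lambda$.

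Suppose that the hypothesis of Lemma \ref{exact} holds up to $\lambda$. Then $\Omega_{\rm f}$ is an eigenvector of each $D_x(\lambda)$. By \eqref{diag} and Lemma \ref{rel}, the gap of $H[\lambda F]$ is then at least $(1-C|g|)\Delta_{\rm f}\ge\frac34\Delta_{\rm f}$. Since $H[\lambda F]-H_{\rm f}$ is norm continuous in $\lambda$, the hypothesis holds up to $\lambda=1$.

Now let $\Lambda\nearrow\Z^d$ and use Lemma \ref{tame}. For the constant configuration $F=g$ we obtain an automorphism $\beta$ which commutes with translations and conserves charge. It satisfies
\[
\beta L\beta^{-1}=L_{\rm f}+\sum_x[D_x,\cdot\,],
\]
where $D_x=\tau_xD_0$ is neutral and $\|D_0\|_{0,n}\le C_n|g|$. After subtracting a constant, $D_x\Omega_{\rm f}=0$.

The state $\omega=\omega_{\rm f}\circ\beta$ is therefore invariant under the interacting dynamics, translations and constant gauge transformations. We identify its GNS vector $B\Omega$ with $\beta(B)\Omega_{\rm f}$. This preserves momentum and charge, and $H_0=H_{\rm f}+\sum_xD_x$ on $\cA\Omega_{\rm f}$. That subspace is invariant under both unitary groups, so it is a core for $H_0$ and for $H_{\rm f}$. By Lemma \ref{rel},
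\begin{equation}\label{formbd}
(1-C|g|)H_{\rm f}\le H_0\le(1+C|g|)H_{\rm f},
\end{equation}
which proves ($\mathrm{C_{gap}}$).

In the sector of charge one, the free spectrum consists of the positive Bloch bands and of states with at least two electrons and one hole. The latter have energy at least $2e_++e_-$. We can thus cover $\overline\cK$ by finitely many open sets $\cK_l$ and choose circles $\Gamma_l\subset\mathbb C$ with the following property. On $1_{\cK_l}(\bk)\cH_1$, the circle $\Gamma_l$ avoids the spectrum of $H_{\rm f}$ and encloses only the band $e$.

By \eqref{formbd}, the resolvents of $H_0$ and $H_{\rm f}$ on this subspace differ by $O(g)$ along $\Gamma_l$. The Riesz projections $P$ and $P_{\rm f}$ then satisfy $\|P-P_{\rm f}\|=O(g)$ and $\|H_0P-H_{\rm f}P_{\rm f}\|=O(g)$. So $P$ maps $\operatorname{Ran}P_{\rm f}\cong L^2(\cK_l)$ isomorphically onto $\operatorname{Ran}P$, and it commutes with $\bk$. Hence $\bk$ has simple Lebesgue spectrum on $\operatorname{Ran}P$, and $H_0$ acts there as a function $E(\bk)$ with $E=e+O(g)$.

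Take $O_j=\beta^{-1}(c^*_{0,j})$. For $\xi\in\operatorname{Ran}P$ the left side of \eqref{weight} is at least $\|P_{\rm f}\xi\|^2\ge\frac12\|\xi\|^2$. It remains to show that $E$ is smooth. For $\zeta\in C_c^\infty(\cK_l)$ the vectors $\xi_j=\zeta(\bk)PO_j\Omega$ and $H_0\xi_j$ lie in $\cA_1\Omega$, by Lemma \ref{cluster}(i). By Lemma \ref{cluster}(ii), the measures $\sum_j\langle\xi_j,1_{dk}(\bk)\xi_j\rangle$ and $\sum_j\langle\xi_j,1_{dk}(\bk)H_0\xi_j\rangle$ have smooth densities. Where $\zeta=1$, the first density is bounded below by \eqref{weight}, and their quotient is $E$.
\end{proof}

For electrons with spin and an $SU(2)$ invariant $h$, as in the Hubbard model, the same proof applies to a band which is simple apart from spin. In that case $H_0$ commutes on $\operatorname{Ran}P$ with $\bk$ and with $SU(2)$, so it is again a function of $\bk$. The multiplicity is two.

\section{Collisions and long range forces}\label{s9}

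For strong interactions our theorems are conditional on ($\mathrm{C_{gap}}$) and ($\mathrm{C_{band}}$). These conditions express that the system is an insulator with a stable quasiparticle, and they have to be checked for each model. When $\kappa(t)$ reaches a point where the band enters the continuum, the carrier can create electron-hole pairs, and \eqref{scl} should no longer be expected to hold.

Theorem \ref{MT5} covers a fixed number of carriers whose orbits do not meet. At a positive density of carriers one expects a collision term in the transport equation of Section \ref{s4}. Our method does not reach this regime, nor metals, where the gap is missing from the start.

We have used the finite range of the interaction throughout. With Coulomb forces the polarization of the sea acts back on the carrier, and the external field in \eqref{scl} should be replaced by the screened one. We also have not computed the term of order $\epsi$ in $\heff$. For independent electrons it contains the Berry connection and the orbital magnetic moment \cite{PST}, and Lemma \ref{rec} provides a starting point for identifying their many-body counterparts.

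\end{document}
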